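# Network Models with Many Channels and Their Sigma-Model Couplings

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove that the $M$-channel Chalker–Coddington network has the conductivities which the large-representation limit of the SU(2N) ($N\to0$) spin chain assigns to the sigma model. For an $L\times L$ sample with $\log L\le c_0M^{1/2}(\log M)^{-1/4}$, interference changes the mean conductivity tensor by $O(M^{-1}\log M\,\log^3L)$, although the tensor itself is of order $M$. Up to sizes $\exp(M^{1/3-\epsilon})$ the change therefore tends to zero. This fixes the topological angle modulo $2\pi$, and it shows without perturbation theory that neither coupling has a one-loop correction. A similar estimate holds for networks of arbitrary geometry.

PACS numbers: 73.43.Cd, 72.15.Rn, 73.23.-b

---

The integer quantum Hall effect is governed by two conductivities. Over short distances $\sigma_{xx}$ and $\sigma_{xy}$ take their classical values. Over long distances interference is believed to drive $\sigma_{xx}$ to zero and $\sigma_{xy}$ to an integer, except at the plateau transitions. (We measure conductivities in units of $e^2/h$.) The field theory of this flow is the $N\to0$, $U(2N)/U(N)\times U(N)$ sigma model with stiffness $\sigma_{xx}$ and topological angle $\theta=2\pi\sigma_{xy}$ [1].

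Most quantitative information comes instead from the network model of Chalker and Coddington [2]. Lee [3] connected the two descriptions. He represented the network as an antiferromagnetic SU(2N) spin chain, and argued that strong mixing of Landau levels produces larger representations. For the representation with $M\gg1$ columns and dimerization $R$ he found

$$\sigma_{xx}=\frac M2\sqrt{1-R^2},\qquad \sigma_{xy}=\frac M2(1-R).\tag{1}$$

Supersymmetric versions of the mapping followed [4,5]. In particular, Zirnbauer [5] transformed the network with random $U(M)$ link matrices exactly into a lattice field theory, and took its continuum limit formally.

These derivations leave the size of the error open. This matters because $\theta$ acts only modulo $2\pi$, so that a correction of relative order $1/M$ to Eq. (1) would destroy all information about it. Perturbation theory predicts that in the unitary class the relative correction to the conductance is of order $1/M^2$ [6,7]. The rigorous work on the network known to us concerns localization on cylinders and far from the transition [8].

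The closest rigorous results on the metallic side in two dimensions are for random band matrices [9,10]. In terms of the bare conductance $g$ (the square of the band width), Lai and Yang [10] prove delocalization for $\log L\le g^{1/2-\epsilon}$. They prove the classical diffusion law for $\log L\le g^{1/4-\epsilon}$, with relative error $(\log L)^{3+\epsilon}/g$. Their model has no Hall term, and an error of that size does not resolve the one-loop order. In this paper we obtain both conductivities of the network to relative order $1/M^2$, apart from logarithms, for $\log L$ almost as large as $M^{1/2}$. We use neither replicas nor a continuum limit.

The network consists of a checker-board of occupied plaquettes, centered on $\mathbb Z^2$, and empty plaquettes, centered on $(\mathbb Z+\frac12)^2$. The links circulate counterclockwise around the occupied plaquettes. Each link carries $M$ channels and an independent Haar-distributed matrix in $U(M)$.

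Neighboring occupied plaquettes touch at a node, which has a fixed unitary $2M\times2M$ scattering matrix. We require only that the block describing tunneling from one occupied plaquette to the other have squared Hilbert–Schmidt norm $Mp_x$ or $Mp_y$, according to the direction of tunneling. The tunneling amplitudes may otherwise vary between channels and between nodes. We assume $\epsilon\le p_x,p_y\le1-\epsilon$ and put $\kappa_\mu=(1-p_\mu)/p_\mu$.

The sample is a block of $L\times L$ nodes with sides parallel to the links, where $L\ge4$ is even. Each occupied plaquette cut by the boundary has one incoming and one outgoing link. We regard this pair as a terminal $a$, located at the center $x_a$ of the plaquette. Let $T_{ab}$ be the total transmission from $b$ to $a$, and let $G_{ab}=M\delta_{ab}-T_{ab}$ be the conductance matrix. We apply the voltages $-\mathbf E\cdot x_a$ and divide the dipole moment of the outgoing currents by the area $L^2/2$. This defines the conductivity tensor

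$$\sigma_{\mu\nu}(L)=\frac2{L^2}\sum_{a,b}x_a^\mu\,G_{ab}\,x_b^\nu.\tag{2}$$

We compare it with

$$\sigma^0=\frac M{1+\kappa_x\kappa_y}\begin{pmatrix}\kappa_y&1\\-1&\kappa_x\end{pmatrix}.\tag{3}$$

Our main result is the following, where $\langle\cdot\rangle$ is the disorder average.

*There are positive constants $c_0$ and $C$, depending only on $\epsilon$, such that for $M\ge C$ and $\log L\le c_0M^{1/2}(\log M)^{-1/4}$,*

$$\big|\langle\sigma_{\mu\nu}(L)\rangle-\sigma^0_{\mu\nu}\big|\le C\,\frac{\log M\,\log^3L}{M}+C\,\frac ML,\tag{4}$$

$$\big\langle|\sigma_{\mu\nu}(L)-\sigma^0_{\mu\nu}|\big\rangle\le C\sqrt{\log M}\,\log L+C\,\frac ML.\tag{5}$$

The term $M/L$ is a classical boundary effect. If we define $R$ by $\kappa_x\kappa_y=(1+R)/(1-R)$, then $(\sigma^0_{xx}\sigma^0_{yy})^{1/2}$ and $\sigma^0_{xy}$ are exactly the two couplings in Eq. (1). The spin chain is the limit in which $p_x$ and $1-p_y$ are small. These are then the two exchange constants, and $R$ becomes their relative difference, as in Ref. [3].

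We derive Eqs. (4) and (5) from a statement about an arbitrary finite network of unitary nodes joined by independent Haar links. Each link has $M$ channels, and each terminal has $M$ incoming and $M$ outgoing channels. Let $V\ge3$ bound the total number of links and terminals.

To *open* a link is to cut it and attach its two ends to a voltage probe [11]. The terminals and the open links will be called ports. The scattering matrix $S$ between the ports is unitary. We set $T_{ab}=\|S_{ab}\|^2$, where $\|\cdot\|$ is the Hilbert–Schmidt norm. The row and column sums of $T$ equal $M$. For real functions on the ports, regarded also as diagonal matrices, put

$$D(f,g)=\mathrm{Tr}\,(fg-fSgS^\dagger),\qquad\text{so that}\qquad D(f,f)=\tfrac12\sum_{a,b}T_{ab}(f_a-f_b)^2.\tag{6}$$

Let $\mathcal H$ be the space of functions vanishing on the terminals. The resistance of an open link $a$ is

$$\rho_a=\sup\{f_a^2:\ f\in\mathcal H,\ D(f,f)\le1\}.$$

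Suppose that all resistances are finite. Then functions $f,g$ on the terminals have unique extensions $f^-,g^+$ such that $D(f^-,\eta)=D(\eta,g^+)=0$ for all $\eta\in\mathcal H$. These extensions obey the maximum principle. The conductance form with floating probes is $D(f^-,g^+)$. Its diagonal values are $D(f^-,f^-)$ and $D(g^+,g^+)$.

When all links are open this form is the classical conductance $G^0(f,g)$. When none is open it is the quantum conductance $G(f,g)$. Let $\rho$ be an upper bound for the resistances when all links are open, and write

$$\lambda=\log M,\qquad P=\frac1{\rho\sqrt\lambda},\qquad\delta=\lambda\rho^2\log V,\qquad |f|_0^2=G^0(f,f)+\frac{\|f\|_\infty^2}M.$$

*There are absolute positive constants $c_1$ and $C$ such that, if $M\ge C$, $M^{-1}\le\rho\le M^{-1/2}$ and $\log V\le c_1P$, then*

$$|\langle G(f,g)\rangle-G^0(f,g)|\le C\delta\,|f|_0|g|_0,\tag{7}$$

$$\langle|G(f,g)-G^0(f,g)|\rangle\le C\delta\,|f|_0|g|_0+C\sqrt{\delta/\rho}\;\|f\|_\infty|g|_0.\tag{8}$$

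We prove this by closing the links one at a time in random order. Closing absorbing ports while following the form (6), or its inverse, is a method of two recent preprints on the Anderson model [12]. The random order is borrowed from approximate Gaussian elimination [13]. The additional ingredient here is an estimate for a single link, whose error is second order in $\rho$ even when the link is almost totally reflecting.

Consider an open link $c$ with $n=M-T_{cc}\ge1/(2\rho)$, and functions $f,g$ on the other ports. Let $\bar f$ and $s(f)^2$ be the mean and variance of $f$ in the distribution $T_{ac}/n$. Let $\bar g$ and $s'(g)^2$ be those of $g$ in the distribution $T_{cb}/n$. Eliminating the probe classically gives the form $\Lambda(f,g)$, which is $D(f,g)$ evaluated with $f_c=\bar f$ and $g_c=\bar g$. Once either of these two values is imposed, the other is immaterial. Closing the link with its Haar matrix gives instead a form

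$$D^{\rm new}=\Lambda+Y.$$

We allow $f$ and $g$ to take values in Euclidean spaces. In that case $Y(f,g)$ is the array $Y(f_i,g_j)$, and $|Y(f,g)|$ is its Euclidean norm. The three estimates we need are as follows, with the average taken over the matrix of $c$ alone.

*For scalar $f$ and $g$,*

$$|\langle Y(f,g)\rangle|\le C\lambda\rho\,s(f)\,s'(g).\tag{9}$$

*For vector-valued $f,g,\varphi$ with $\|\varphi\|_\infty^2\le2\rho$, and with $W=\exp(2P|Y(\varphi,\varphi)|)$,*

$$\langle W\rangle\le C,\tag{10}$$

$$\langle W|Y(f,g)|^2\rangle\le C\lambda\min\{\|f\|_\infty^2s'(g)^2,\ \|g\|_\infty^2s(f)^2\}.\tag{11}$$

To obtain them we close $c$ one channel at a time. When $k$ channels remain, write

$$S=\begin{pmatrix}S_0&t\\t'&r\end{pmatrix},\qquad h=\|r\|^2,\qquad n=\|t\|^2=\|t'\|^2=k-h,$$

where $r$ is the $k\times k$ reflection block of $c$. The means are now given by $n\bar f=\mathrm{Tr}\,t^\dagger ft$ and $n\bar g=\mathrm{Tr}\,t'gt'^\dagger$. If $n$ becomes zero we keep their previous values. The form

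$$\Lambda_k(f,g)=\mathrm{Tr}\,(fg-fS_0gS_0^\dagger)-n\bar f\bar g$$

interpolates between $\Lambda_M=\Lambda$ and $\Lambda_0=D^{\rm new}$. By unitarity it is unchanged when constants are added to $f$ and $g$. Replacing $S$ by $S^\dagger$ exchanges the roles of $(t,f)$ and $(t'^\dagger,g)$, so every estimate below has a mirror image.

Let $U$ be the remaining Haar matrix. Choose a uniformly distributed unit vector $v$ and put $u=Uv$. Then $u$ and $v$ are independent and uniform, and given these vectors the rest of $U$ is Haar distributed in dimension $k-1$. Put

$$w=v^\dagger ru,\qquad\gamma=(1-w)^{-1},\qquad\xi^\dagger=\gamma\,v^\dagger r(1-uu^\dagger).$$

Feeding the outgoing channel $v$ into the incoming channel $u$ has the effect

$$S_0\to S_0+\gamma\,tuv^\dagger t',\qquad t\to tF,\qquad F=1-uu^\dagger+u\xi^\dagger.\tag{12}$$

We have $FF^\dagger=1+\Delta$, where

$$\Delta=u\xi^\dagger+\xi u^\dagger-(1-|\xi|^2)uu^\dagger.$$

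A matrix of the form $A=t^\dagger ft$ becomes $F^\dagger AF$. Hence $\mathrm{Tr}A$ changes by $\mathrm{Tr}A\Delta$, and $\mathrm{Tr}A^2$ changes by $2\,\mathrm{Tr}A^2\Delta+\mathrm{Tr}A\Delta A\Delta$. The change of $S_0$ has rank at most one and operator norm at most two. The change of $S_0^\dagger S_0$ therefore has trace norm at most four, and in particular $n$ changes by at most four.

Let $\langle\cdot\rangle_k$ be the average over $u$ and $v$. We write $X\prec b$ if $\langle|X|^q\rangle_k^{1/q}\le C_qb$ for each $q$, provided that $k$ exceeds a constant depending on $q$. Such bounds can be multiplied, by Hölder's inequality. They pass from components to Euclidean norms, by Minkowski's inequality. Only finitely many $q$ will be needed, so everything below holds for $k>k_0$, where $k_0\ge16$ is an absolute constant.

The standard moment bounds on the sphere, obtained by normalizing a Gaussian vector, are

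$$|Xu|\prec\frac{\|X\|}{\sqrt k},\qquad v^\dagger Xu\prec\frac{\|X\|}k,\qquad u^\dagger Xu-\frac{\mathrm{Tr}X}k\prec\frac{\|X\|}k.$$

The probability that $1-|w|^2<b$ is at most $b^{k-1}$. It follows that $(1-|w|^2)^{-1}\prec1$ and $\gamma\prec1$. Conditioning on $u$, we then find for Hermitian $A$

$$|w|^2\prec\frac h{k^2},\qquad|\xi|^2\prec\frac hk,\qquad\xi^\dagger Au\prec\frac{\|A\|}k,\qquad\xi^\dagger A\xi\prec\frac{\|A\|}{\sqrt k}.$$

Averaging over the phase of $u$ sends $\gamma u$ to zero and $|\gamma|^2$ to $(1-|w|^2)^{-1}$. Since $|\xi|^2=|\gamma|^2(1-|w|^2-|t'^\dagger v|^2)$, it sends $\Delta$ to

$$-\,uu^\dagger\,\frac{|t'^\dagger v|^2}{1-|w|^2}.$$

With the notation $[A]^2=\|A\|^2+(\mathrm{Tr}A)^2$, these facts give

$$\mathrm{Tr}A\Delta\prec\frac{[A]}k,\qquad\langle\mathrm{Tr}A\Delta\rangle_k=-\frac n{k^2}\mathrm{Tr}A+O\!\Big([A]\frac{nh}{k^4}\Big),\qquad\mathrm{Tr}A\Delta A\Delta\prec\frac{[A]^2}{k^{3/2}}.\tag{13}$$

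For the last bound we expanded $\Delta$. The factor $\xi^\dagger A\xi$ occurs only in the product $(\xi^\dagger A\xi)(u^\dagger Au)$.

We say that a nonnegative quantity $Z$ has *weight* $j$ if in one step

$$Z^{\rm new}-Z\prec Z/k,\qquad\langle Z^{\rm new}\rangle_k\le Z\,(1-jn/k^2+Ck^{-3/2}).$$

Weights add under multiplication. If $j\ge0$, Taylor's formula gives $\langle(Z^{\rm new})^8\rangle_k\le(1+Ck^{-3/2})Z^8$. As $\sum k^{-3/2}$ converges,

$$\langle Z_\tau^8\rangle\le CZ_M^8\tag{14}$$

for any stopping value $\tau\ge k_0$ of $k$ up to which the weight condition holds.

By Eq. (13), $\mathrm{Tr}\,t^\dagger ft$ has weight 1 for every fixed $f\ge0$, and $[t^\dagger ft]^2$ has weight 2 for every fixed real $f$. Let $d=-\mathrm{Tr}\,t^\dagger t\Delta$ be the decrease of $n$. Then

$$d\prec n/k,\qquad\langle d\rangle_k=n^2/k^2+O(n^2h/k^4).$$

As long as $n\ge8$ we have $n-d\ge n/2$, so $1/n$ has weight $-1$.

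Under the same condition, the quantity

$$z=\frac1n-\frac1k=\frac h{kn}$$

has weight zero. To see this, put $d_0=n^2/(k^2-h)=n^2/k^2+O(n^2h/k^4)$. Then

$$z^{\rm new}-z=\frac1{n-d}-\frac1{n-d_0}=\frac{d-d_0}{(n-d_0)^2}+O\!\Big(\frac{(d-d_0)^2}{n^3}\Big).$$

We claim that $d-d_0\prec nh/k^2$. For $n\le h$ this follows from $d\prec n/k$. For $h<n$ it follows from $d-1=-|\xi|^2+\mathrm{Tr}\,r^\dagger r\Delta\prec h/k$. Consequently

$$z^{\rm new}-z\prec\frac zk,\qquad|\langle z^{\rm new}-z\rangle_k|\le C\Big(\frac h{k^4}+\frac{h^2}{nk^4}\Big)\le\frac{Cz}{k^2}.$$

Let $\tau$ be the first value of $k$, counting down from $M$, at which $z>1/(4k_0^2)$ or $k=k_0$. Let $\mathcal B$ be the event $z_\tau>1/(4k_0^2)$. Before $\tau$ we have $n\ge k_0/2\ge8$. Since $z_M\le2\rho$, Eq. (14) gives

$$\mathrm{Prob}(\mathcal B)\le C\rho^8\le CM^{-4}.\tag{15}$$

Outside $\mathcal B$ we reach $k=k_0$ with $h\le1/4$.

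We now center $f$ and $g$ by their initial means $\bar f_M,\bar g_M$ and define

$$e_k=\|(f-\bar f_M)t\|^2,\qquad e_k'=\|t'(g-\bar g_M)\|^2,$$

with a sum over components understood. For scalar functions we also define

$$\omega_k=\frac{[t^\dagger(f-\bar f_M)t]^2}{n^2},\qquad\omega_k'=\frac{[t'(g-\bar g_M)t'^\dagger]^2}{n^2}.$$

Write $s=s(f)$ and $s'=s'(g)$ for the initial standard deviations. The quantity $e'_k$ has weight 1 throughout, and $e_M'\le Ms'^2$. Up to $\tau$, the ratio $e_k'/n$ has weight zero, and it starts at $s'^2$. Outside $\mathcal B$ we use $e_k'\le k\,(e_k'/n)$. On $\mathcal B$ we use Hölder's inequality with Eqs. (14) and (15). The result is

$$\langle e_k'^{\,2}\rangle^{1/2}\le Cks'^2\qquad(k_0\le k\le M).\tag{16}$$

Up to $\tau$, the quantities $\omega_k$ and $\omega_k'$ also have weight zero. Their initial values are small, because the matrices in their numerators start out traceless:

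$$\omega_M\le e_M/n_M^2\le2\rho s^2,\qquad\omega_M'\le2\rho s'^2.\tag{17}$$

This is the source of the factor $\rho$ in Eq. (9).

Next we compute the increment $Y_k=\Lambda_{k-1}-\Lambda_k$. For this purpose we may center $f$ and $g$ by their *current* means, so that $A=t^\dagger ft$ and $B=t'gt'^\dagger$ are traceless. From Eq. (12),

$$Y_k(f,g)=-2\,\mathrm{Re}\,\big(\gamma\,v^\dagger t'gS_0^\dagger ftu\big)-|\gamma|^2(u^\dagger Au)(v^\dagger Bv)-\frac{\alpha\beta}{n^{\rm new}}.\tag{18}$$

Here $\alpha=n^{\rm new}\bar f^{\rm new}=\mathrm{Tr}A\Delta$ and $\beta=n^{\rm new}\bar g^{\rm new}$, and $\alpha/n^{\rm new}$ is to be read as $\bar f^{\rm new}$. By Eq. (13), $\alpha\prec\|A\|/k$ and $\beta\prec\|B\|/k$. We also have

$$\|B\|^2\le e_k',\qquad\|t'gS_0^\dagger ft\|^2\le C\|f\|_\infty^2e_k',\qquad|u^\dagger Au|\le C\|f\|_\infty.$$

Each $T_{ac}$ with $a\ne c$ has weight 1, so $\sum_{a\neq c}|T_{ac}^{\rm new}-T_{ac}|\prec n/k$. The distribution $T_{ac}/n$ therefore changes by $\prec1/k$ in total variation. It follows that $\bar f^{\rm new}\prec\|f\|_\infty/k$, however small $n$ may be.

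The first term of Eq. (18) has zero phase average. In the second, $u^\dagger Au$ and $v^\dagger Bv$ are independent and have zero mean. After the phase average we may therefore replace $|\gamma|^2$ by $|w|^2/(1-|w|^2)\prec1/k$. Thus for all $k>k_0$,

$$Y_k\prec\frac{\|f\|_\infty\sqrt{e_k'}}k,\qquad|\langle Y_k\rangle_k|\le C\,\frac{\|f\|_\infty\sqrt{e_k'}}{k^2}.\tag{19}$$

Before $\tau$, and for scalar functions, we can do better. Re-centering subtracts a multiple of $t^\dagger t$ from $A$, and $\|t^\dagger t\|\le n$. Hence $\|A\|^2\le2n^2\omega_k$, and likewise $\|B\|^2\le2n^2\omega_k'$. Using $u^\dagger Au\prec\|A\|/k$ and $n^{\rm new}\ge n/2$, we get

$$|\langle Y_k\rangle_k|\le C\|A\|\|B\|\Big(\frac1{k^3}+\frac1{k^2n}\Big)\le\frac Ck\sqrt{\omega_k\omega_k'}.\tag{20}$$

We close the last $k$ channels all at once. This adds $H=tU(1-rU)^{-1}t'$ to $S_0$. With $f$ and $g$ again centered by their current means,

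$$\Lambda_0-\Lambda_k=-\mathrm{Tr}\,f\big(Hg(S_0+H)^\dagger+S_0gH^\dagger\big).\tag{21}$$

Multiply $U$ by a complex number. Then $H$ is a rational function of that number, analytic in the unit disc and zero at its center. On the circle $S_0+H$ is unitary, so there are no poles there. Averaging over the circle shows that, conditionally on the previous steps,

$$\langle H\rangle=0,\qquad\langle HH^\dagger\rangle=tt^\dagger,\qquad\langle H^\dagger H\rangle=t'^\dagger t'.\tag{22}$$

The conditional mean of Eq. (21) is therefore $-\langle\mathrm{Tr}\,fHgH^\dagger\rangle$. By the Cauchy–Schwarz inequality its modulus is at most $\sqrt{e_ke_k'}$. If $h\le1/4$, then $(1-rU)^{-1}$ has operator norm at most two, and the modulus is also at most $4\|A\|\|B\|$.

Equation (9) now follows by stopping at $k=\tau$ and adding three contributions. The steps before $\tau$ contribute at most $C\lambda\rho ss'$, by Eqs. (14), (17) and (20). Outside $\mathcal B$ the remainder contributes at most $C\langle\sqrt{\omega_\tau\omega_\tau'}\rangle\le C\rho ss'$. On $\mathcal B$ it contributes at most $CMss'\,\mathrm{Prob}(\mathcal B)^{1/2}\le C\rho ss'$.

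For Eqs. (10) and (11) we continue to $k_0$ in every case. Write $Y=Y^{(1)}+Y^{(2)}$, with

$$Y^{(1)}=\sum_{k>k_0}Y_k,\qquad Y^{(2)}=\Lambda_0-\Lambda_{k_0}.$$

The rank of $H$ is now at most $k_0$. Estimating Eq. (21) in the trace norm gives $|Y^{(2)}(f,g)|\le C\|f\|_\infty\|Hg\|$. This is at most $C\|f\|_\infty\|g\|_\infty$, and by Eq. (22) its conditional second moment is at most $C\|f\|_\infty^2e_{k_0}'$.

The same trace-norm estimate, with rank one, bounds the sum of the first two terms of Eq. (18). In the third term $|\bar f^{\rm new}|\le C\|f\|_\infty$, and $|\beta|\le C\|g\|_\infty$ by the bound on the change of $S_0^\dagger S_0$. Hence

$$|Y_k(f,g)|\le C\|f\|_\infty\|g\|_\infty.\tag{23}$$

Take first $f=g=\varphi$, so that $e_k'\le Ck\rho$. By Eqs. (19) and (23), $Y^{(1)}(\varphi,\varphi)$ differs by at most $C\rho$ from a martingale. The increments of this martingale are at most $C\rho$, and their conditional variances sum to at most $C\rho^2\lambda$. Bernstein's inequality in Hilbert space [14] gives $\langle\exp(4P|Y^{(1)}(\varphi,\varphi)|)\rangle\le C$ for large $M$. Since $P|Y^{(2)}(\varphi,\varphi)|\le C$, we have

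$$W\le CW_1,\qquad W_1=\exp\big(2P|Y^{(1)}(\varphi,\varphi)|\big),\qquad\langle W_1^2\rangle\le C.$$

This proves Eq. (10).

For general $f$ and $g$, Burkholder's inequality [14] with Eqs. (16) and (19) gives

$$\langle|Y^{(1)}(f,g)|^4\rangle^{1/2}\le C\|f\|_\infty^2s'^2\Big[\sum_{k\le M}k^{-1}+\Big(\sum_{k\le M}k^{-3/2}\Big)^2\Big]\le C\lambda\|f\|_\infty^2s'^2.$$

By the Cauchy–Schwarz inequality, $\langle W_1|Y^{(1)}(f,g)|^2\rangle$ obeys the same bound. Moreover,

$$\langle W_1|Y^{(2)}(f,g)|^2\rangle\le C\|f\|_\infty^2\langle W_1e_{k_0}'\rangle\le C\|f\|_\infty^2s'^2.$$

Together with the mirror image, this proves Eq. (11).

We now return to the whole network. Starting with all links open, we close at each step a link $c$ chosen uniformly among the $m$ links still open. Suppose that all resistances are at most $2\rho$ before the step.

Testing the definition of $\rho_c$ with the indicator of $c$ gives $M-T_{cc}\ge1/(2\rho)$, as required above. A variance is at most the second moment about any value. Hence, for any function $g$ on the ports,

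$$\sum_c\big(s(g)^2+s'(g)^2\big)\le2\rho\sum_{c,a}(T_{ac}+T_{ca})(g_a-g_c)^2\le8\rho\,D(g,g).\tag{24}$$

Let $\varphi=(\varphi_i)$ be a basis of $\mathcal H$ that is orthonormal for the symmetric part of $D$. Then $|\varphi(a)|^2=\rho_a\le2\rho$, so Eqs. (10) and (11) apply to it. We call the step *regular* if $|Y(\varphi,\varphi)|\le1/2$ and all resistances are still at most $2\rho$ afterwards. We stop the process at the first irregular step.

To show that such a step is unlikely, let $\hat Y$ be the symmetric part of the matrix $Y(\varphi,\varphi)$. For any $\eta$ on the remaining ports, $\Lambda(\eta,\eta)$ equals $D(\eta,\eta)$ for a suitable value of $\eta_c$. When $|Y(\varphi,\varphi)|\le1/2$, it follows that for $a\ne c$

$$\rho_a^{\rm new}\le\varphi(a)\cdot(1+\hat Y)^{-1}\varphi(a).$$

Put $\hat e=\varphi(a)/\sqrt{\rho_a}$, $g=\hat e\cdot\varphi$ and $\zeta=|\hat Y\hat e|$. The function $g$ does not depend on $c$, and $D(g,g)=1$. Expanding the inverse, we obtain $\rho_a^{\rm new}/\rho_a\le1-Y(g,g)+2\zeta^2$. Since $|Y(g,g)|\le\zeta\le|Y(\varphi,\varphi)|$, this implies

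$$(\rho_a^{\rm new}/\rho_a)^P\;\mathbf 1_{|Y(\varphi,\varphi)|\le1/2}\le1-P\,Y(g,g)+4P^2\zeta^2W.\tag{25}$$

The right side is always positive, so Eq. (25) also holds when the indicator vanishes.

We have $2\zeta^2\le|Y(\varphi,g)|^2+|Y(g,\varphi)|^2$. By Eqs. (9), (11) and (24), the average of the right side of Eq. (25) over $c$ and its matrix is at most

$$1+CP^2\lambda\rho^2/m=1+C/m.$$

Follow $\rho_a^P$ until the process stops, setting it to zero if $a$ is closed or if a step has $|Y(\varphi,\varphi)|>1/2$. Since $\sum1/m\le1+\log V$, its final mean is at most $\rho^PV^C$. We apply Markov's inequality to this quantity and to Eq. (10), and sum over the links. For $c_1$ small,

$$\mathrm{Prob}(\text{some step is irregular})\le V^{C+1}2^{-P}+CVe^{-P}\le e^{-P/2}.\tag{26}$$

Let $G^j$ be the conductance form with floating probes after $j$ steps, set to zero from the first irregular step on. In a regular step $g^+$ changes by a function $\eta$ that vanishes on the terminals. We have $\Lambda(\eta,g^+)=\Lambda(f^-,\eta)=0$, and therefore

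$$\tfrac12\Lambda(\eta,\eta)\le D^{\rm new}(\eta,\eta)=-Y(\eta,g^+)\le\Lambda(\eta,\eta)^{1/2}\,|Y(\varphi,g^+)|.$$

The new conductance is $D^{\rm new}(f^-,g^++\eta)=G^j(f,g)+Y(f^-,g^+)+Y(f^-,\eta)$. Hence

$$\big|G^{j+1}(f,g)-G^j(f,g)-Y(f^-,g^+)\big|\le2\,|Y(f^-,\varphi)|\,|Y(\varphi,g^+)|.\tag{27}$$

At the irregular step, if there is one, the left side is at most $CMV\|f\|_\infty\|g\|_\infty$ by the maximum principle. Because $P\ge\sqrt{M/\lambda}$ and $\log V\le c_1P$, we have $MVe^{-P/2}\le M^{-3}\le\delta/M$. By Eq. (26), that step therefore contributes at most $C\delta\|f\|_\infty\|g\|_\infty/M$ on average.

For fixed $c$, Eqs. (9) and (11) bound both $|\langle Y(f^-,g^+)\rangle|$ and the mean of the right side of Eq. (27) by $C\lambda\rho\,s(f^-)s'(g^+)$. We average over $c$ using Eq. (24) and sum over the steps. With $m_i$ the number of links open after $i$ steps,

$$|\langle G^j(f,g)\rangle-G^0(f,g)|\le C\lambda\rho^2\sum_{i<j}\frac{\langle G^i(f,f)\rangle^{1/2}\langle G^i(g,g)\rangle^{1/2}}{m_i}+\frac{C\delta}M\|f\|_\infty\|g\|_\infty.\tag{28}$$

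Now $\delta\le c_1\rho\sqrt\lambda$ is small. Taking $f=g$ and maximizing over $j$ therefore gives $\langle G^j(f,f)\rangle\le2|f|_0^2$. The last $G^j$ equals $G$ unless a step is irregular, and that event contributes no more than the last term of Eq. (28). Substituting back into Eq. (28) proves Eq. (7).

All the terms just estimated were in fact bounded in mean absolute value. What remains of $G-G^0$ is the sum of the centered variables $Y(f^-,g^+)$. This is a martingale. By Eqs. (11) and (24) its variance is at most $C\lambda\rho\log V\,\|f\|_\infty^2|g|_0^2$, which proves Eq. (8).

It remains to specialize to the checker-board. With all links open, Eq. (6) is the energy of a square resistor lattice whose sites are the links and whose conductances are at least $\epsilon M/2$. The resistance from any site to the boundary is at most $C\log L/M$ [15], and we take this as $\rho$. We may take $V=3L^2$. For small $c_0$, the assumption on $L$ gives $\rho\le M^{-1/2}$ and $\log V\le c_1P$.

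The classical problem has a known solution [16], which we recall. Give each link the voltage $\psi+\chi$, where $\psi$ and $\chi$ are linear functions evaluated at the centers of the adjacent occupied and empty plaquettes respectively. A probe floats when its voltage is the transmission-weighted mean of the voltages on the two links feeding it. At the two kinds of node this condition reads

$$\partial_x\psi=\kappa_x\,\partial_y\chi,\qquad\partial_y\psi=-\kappa_y\,\partial_x\chi.$$

The net tunneling currents between neighboring occupied plaquettes are then $j_x=-M\partial_y\chi$ and $j_y=M\partial_x\chi$. With $\mathbf E=-\nabla(\psi+\chi)$ we obtain

$$ME_x=\kappa_xj_x-j_y,\qquad ME_y=j_x+\kappa_yj_y,$$

that is, $\mathbf j=\sigma^0\mathbf E$. There are $L^2/2$ nodes of each kind. By current conservation on each occupied plaquette, the dipole moment of the terminal currents is $L^2\mathbf j/2$.

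For $|\mathbf E|=1$, the terminal voltages of this solution differ from $-\mathbf E\cdot x_a$ by a bounded function $b$. To estimate its effect, apply the same solution to the network with all arrows reversed. This gives a function equal to $x^\mu$ up to a bounded term, whose image under the transpose of $G^0$ has entries $O(M)$. The rows and columns of $G^0$ have absolute sums at most $2M$, and there are $2L$ terminals. Hence $G^0(x^\mu,b)=O(ML)$, and

$$G^0(x^\mu,x^\nu)=\tfrac12L^2\sigma^0_{\mu\nu}+O(ML).\tag{29}$$

With the origin inside the sample, $\|x^\mu\|_\infty\le CL$ and $|x^\mu|_0^2\le CML^2$. Furthermore,

$$M\delta\le\frac{C\lambda\log^3L}M\le C\sqrt\lambda\,\log L,\qquad\sqrt{M\delta/\rho}\le C\sqrt\lambda\,\log L.$$

Equations (7), (8) and (29) now give Eqs. (4) and (5).

We conclude that the network is a metal throughout the stated range of sizes, and that for $L\gg1$ its conductivities are self-averaging. For $M^{1+\epsilon}\le L\le\exp(M^{1/3-\epsilon})$ the right side of Eq. (4) tends to zero. On these scales the mean $\sigma_{xx}$ has neither a weak-localization term of order $\log L$ nor a shift of order one. The angle $\theta=2\pi\langle\sigma_{xy}\rangle$ satisfies

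$$\theta=\pi M(1-R)+o(1).\tag{30}$$

In particular, $\theta$ can equal $(2l+1)\pi$ only at $R=1-(2l+1)/M+o(1/M)$. These are the points at which the sigma model places the successive plateau transitions of a network with strongly mixed Landau levels.

The result concerns large $M$ and weak coupling. It does not establish those transitions or their exponent, and it says nothing about $M=1$. Nor do we expect its range to be optimal. The two-loop beta function [6] suggests that the error in Eq. (4) grows only like $M^{-1}\log L$, and that the metal persists until $\log L$ is of order $M^2$. Our restriction on $L$ comes from the sum over links in Eq. (26).
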